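\documentclass[oneside,11pt]{amsart}

\title{Borel Boundedness Does Not Imply Hyperfiniteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[marginratio=1:1]{geometry}
\usepackage{amssymb}
\usepackage{mathpazo}
\usepackage{tikz}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\newtheorem*{claim*}{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\sfa}{\mathsf{a}}\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfd}{\mathsf{d}}\newcommand{\sfi}{\mathsf{i}}
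\newcommand{\sfp}{\mathsf{p}}\newcommand{\sfr}{\mathsf{r}}
\newcommand{\sfs}{\mathsf{s}}\newcommand{\sft}{\mathsf{t}}
\newcommand{\sfu}{\mathsf{u}}

\begin{document}

\begin{abstract}
  Boykin and Jackson left open whether every Borel bounded countable Borel equivalence relation is hyperfinite. We show that the answer is no, by constructing a measure-preserving action of a free group whose orbit equivalence relation is hyperfinite on a Borel set exactly when that set is null. The construction yields continuum many pairwise incomparable examples, each an immediate successor of $E_0$ under Borel reducibility. We also determine which of the nine properties that Coskey and Schneider derived from cardinal characteristics imply hyperfiniteness. The property corresponding to $\mathfrak p$ is equivalent to hyperfiniteness, and our examples have all the properties except those corresponding to $\mathfrak p$ and $\mathfrak s$.
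\end{abstract}

\maketitle

\section{Introduction}

The \emph{hyperfinite} equivalence relations are the increasing unions of sequences of Borel equivalence relations with finite classes. The \emph{union problem} of Dougherty, Jackson, and Kechris \cite{djk} asks whether this class is itself closed under countable increasing unions. Boykin and Jackson \cite{bj} proved that such a union is hyperfinite whenever it has the following property.

\begin{defn}[\cite{bj}]
  A countable Borel equivalence relation $E$ on $X$ is \emph{Borel bounded} if every Borel $\phi\colon X\to\omega^\omega$ admits a Borel $\psi\colon X\to\omega^\omega$ such that $\phi(x)\leq^*\psi(x)$ for all $x$, and $\psi(x)=^*\psi(y)$ whenever $x\mathrel{E}y$.
\end{defn}

Here $\leq^*$ and $=^*$ mean that the relation holds in all but finitely many coordinates. Hyperfinite relations are Borel bounded, and the converse was left open; see \cite[Question~1.4]{cs}.

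\begin{question}\label{q:main}
  Must a Borel bounded equivalence relation be hyperfinite?
\end{question}

Thomas \cite{thomas} deduced from Martin's Conjecture that Turing equivalence is not Borel bounded, and a recent preprint of Liu \cite{liu} removes this hypothesis. Naryshkin and Vaccaro \cite{nv} proved that Question~\ref{q:main} has a positive answer for relations that are both treeable and amenable. Our main result is that the answer is negative in general, already for treeable relations.

\begin{thm}\label{thm:main}
  There are $2^{\aleph_0}$ free, ergodic, measure-preserving Borel actions of the free group on two generators on standard probability spaces, whose orbit equivalence relations are pairwise incomparable under Borel reducibility, and each of which has the following properties. Write $\mu$ for the measure and $E$ for the orbit equivalence relation.
  \begin{enumerate}
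  \item[(i)] For every Borel set $B$, the restriction $E\rest B$ is hyperfinite if and only if $\mu(B)=0$.
  \item[(ii)] $E$ is Borel bounded but not hyperfinite.
  \item[(iii)] $E_0<_BE$, and every Borel equivalence relation $F\leq_BE$ satisfies $F\leq_BE_0$ or $E\leq_BF$.
  \end{enumerate}
\end{thm}

Coskey and Schneider \cite{cs} placed Borel boundedness, which they call property $\sfb$, in a family of nine properties $\sfs,\sfp,\sft,\sfa,\sfb,\sfd,\sfr,\sfu,\sfi$ modeled on cardinal characteristics of the continuum. They showed that $\sfs$ is smoothness and proved a diagram of implications. They left open whether any of the properties characterizes hyperfiniteness, and whether any of them fails to imply it. We decide this for all nine.

\begin{thm}\label{thm:diagram}
  The following hold for countable Borel equivalence relations.
  \begin{enumerate}
  \item[(i)] Property $\sfp$ is equivalent to hyperfiniteness.
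  \item[(ii)] Property $\sfb$ implies property $\sft$.
  \item[(iii)] The relations of Theorem~\ref{thm:main} have properties $\sfb$, $\sfd$, $\sfr$, $\sfu$, $\sfi$, $\sft$, and $\sfa$.
  \end{enumerate}
  In particular, $\sfs$ and $\sfp$ are the only ones among the nine properties that imply hyperfiniteness.
\end{thm}

Our starting point is an idea of Greb\'ik and Lutz \cite{gl}. Conley and Miller \cite{cm} had raised the problem of finding a successor of $E_0$ under \emph{measure} reducibility. Greb\'ik and Lutz approached it through \emph{lossless expansion}, which says that sets of small measure span subgraphs of average degree at most slightly above $2$. They showed that this makes the orbit equivalence relation $\nu$-almost everywhere hyperfinite for each measure $\nu$ singular to $\mu$, and they proposed random constructions as candidates. Lossless expansion and measure successors are also the subject of the recent preprint \cite{mhle}. We include a proof of the expansion we need, but claim no priority for the existence of lossless expanders or for the measure-theoretic forms of our results.

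An almost-everywhere statement does not settle Question~\ref{q:main}, since the function $\psi$ has to work at every point, and it is open whether measure-hyperfinite relations are hyperfinite. The step that takes us to Theorem~\ref{thm:main}(i) is a convex hull construction, which lets us orient the edges of a small open set one clopen piece at a time, without revising earlier choices. A theorem from \cite{nv} then gives hyperfiniteness.

The paper proceeds as follows. Section~2 collects the results that we quote. In Section~3 we build the actions as inverse limits of random lifts and prove that they expand losslessly. Section~4 shows that their null sets are hyperfinite, and Section~5 completes the proof of Theorem~\ref{thm:main}. Section~6 treats property $\sfp$ and is independent of Sections~3--5. In Section~7 we finish the proof of Theorem~\ref{thm:diagram} and record what remains open.

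\section{Preliminaries}

We write $E\leq_BF$ if there is a Borel map $f$ with $x\mathrel{E}y\iff f(x)\mathrel{F}f(y)$, and $E_0$ for eventual equality on $2^\omega$. The following facts can be found in \cite{djk,jkl}. A countable Borel equivalence relation is hyperfinite if and only if it is Borel reducible to $E_0$, and it is nonsmooth if and only if $E_0$ is Borel reducible to it. Its restrictions to a Borel set and to the saturation of that set are Borel bireducible. A free action of a nonamenable group that preserves a probability measure is not hyperfinite.

In each of the properties of \cite[Definition~4.6]{cs} we are given a Borel map $x\mapsto\langle\phi(x)(n):n\in\omega\rangle$ such that the family $\mathcal A(x)=\set{\phi(x)(n):n\in\omega}$ depends only on the $E$-class of $x$. We must find a Borel homomorphism $\psi$ from $E$ to $=^*$ that diagonalizes against $\mathcal A(x)$. We work directly with three of these properties, in which $\psi(x)$ and the members of $\mathcal A(x)$ are infinite subsets of $\omega$.
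\begin{list}{$\circ$}{\leftmargin=6mm\itemsep=1mm}
\item Property $\sfp$: if each $\mathcal A(x)$ is centered (its finite subfamilies have infinite intersection), then $\psi$ can be found with $\psi(x)\subset^*A$ for all $A\in\mathcal A(x)$.
\item Property $\sft$: the same conclusion, assuming that each $\mathcal A(x)$ is a $\subset^*$-chain which is well-ordered modulo finite sets.
\item Property $\sfa$: if each $\mathcal A(x)$ is an infinite almost disjoint family, then $\psi$ can be found with $\psi(x)\cap A$ finite for all $A\in\mathcal A(x)$.
\end{list}
As in \cite[Example~5.3]{cs}, almost disjoint families are required to be infinite; otherwise a finite partition of $\omega$ would refute $\sfa$ trivially. The remaining properties enter only through the next theorem.

\begin{thm}[{\cite[Sections~6 and~7]{cs}}]\label{thm:cs}
  Property $\sfs$ is equivalent to smoothness. Hyperfinite relations have property $\sfp$. Moreover, $\sfp$ implies $\sfb$, $\sft$, and $\sfa$; $\sfb$ implies $\sfd$ and $\sfr$; and $\sfr$ implies $\sfu$ and $\sfi$.
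\end{thm}

Throughout, $\Gamma$ is the free group on $a,b$, and $\Sigma=\set{a,a^{-1},b,b^{-1}}$. We regard a $\Gamma$-set $V$ as a graph, possibly with loops and parallel edges. Its edges are the pairs $e=(v,s)$ with $s\in\set{a,b}$, and the ends of $e$ are $e^-=v$ and $e^+=sv$. A set \emph{spans} the edges that have both ends in it. A \emph{path} is a sequence $x_0,\ldots,x_\ell$ together with letters $s_i\in\Sigma$ such that $x_i=s_ix_{i-1}$. It is \emph{reduced} if $s_{i+1}\neq s_i^{-1}$ for all $i$. The \emph{adjacency operator} is given by $\mathbf Ah(x)=\sum_{s\in\Sigma}h(sx)$. If $\mu$ is an invariant probability measure (the uniform one, when $V$ is finite), we put
\[
\ed(S)=\mu(S\cap a^{-1}S)+\mu(S\cap b^{-1}S)\;.
\]

We shall use two substantial results from the literature. The first is due to Bordenave and Collins.

\begin{thm}[{\cite[Theorem~2 of the arXiv version]{bc}}]\label{thm:bc}
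  Fix $r\times r$ matrices $M_0=M_0^*$ and $M_1,\ldots,M_q$. Let $S_1,\ldots,S_q$ be independent, uniformly random $N\times N$ permutation matrices, and restrict
  \[
  M_0\otimes1+\sum_{i=1}^q\left(M_i\otimes S_i+M_i^*\otimes S_i^*\right)
  \]
  to $\mathbb C^r\otimes\mathbf 1^\perp$. As $N\to\infty$, the spectrum of this operator converges in probability, in Hausdorff distance, to the spectrum of the operator obtained by replacing the $S_i$ with the generators of the free group of rank $q$ in its regular representation.
\end{thm}

The second is a special case of the theorem of Naryshkin and Vaccaro that treeable hyper-u-amenable relations are hyperfinite.

\begin{thm}[\cite{nv}]\label{thm:nv}
  Let $G$ be an acyclic Borel graph of bounded degree. Suppose that for every $\eps>0$ there is a Borel assignment $x\mapsto\lambda_x$ of a probability vector on the component of $x$, such that $\|\lambda_x-\lambda_y\|_1\leq\eps$ for all adjacent $x,y$. Then the connectedness relation of $G$ is hyperfinite.
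\end{thm}

\section{Towers of random lifts}

Let $V$ be a finite $\Gamma$-set. An \emph{$N$-lift} of $V$ is a $\Gamma$-set $V'=V\times\set{1,\ldots,N}$ whose action has the form
\[
s(v,i)=(sv,\sigma_{(v,s)}(i))\qquad(s=a,b)\;,
\]
where each $\sigma_e$ is a permutation. The sets $\set{v}\times\set{1,\ldots,N}$ are its \emph{fibers}, and $\bar y$ denotes the image in $V$ of a point or edge $y$. In a \emph{random lift} the $\sigma_e$ are independent and uniform. \emph{With high probability} means with probability tending to $1$ as $N\to\infty$, with $V$ fixed.

Replacing the $\sigma_e$ by the generators of a free group $\Phi$ with one generator for each edge, acting on $\Phi$ by translation, we obtain a $\Gamma$-set $\tilde V=V\times\Phi$. A reduced path in $V$ spells a reduced word in these generators, so $\Gamma$ acts freely on $\tilde V$, and $\tilde V$ is a forest.

We will study a dense subgraph through its projections to smaller $\Gamma$-sets. These are weightings of the following kind. In this section $0<\eps\leq1$.

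\begin{defn}
  An \emph{$\eps$-dense weighting} of $V$ consists of nonnegative functions $f$ on points and $g$ on edges such that $g(e)\leq\min(f(e^-),f(e^+))$ for all $e$, and such that for every $T\subset V$, the edges with an end in $T$ have total $g$-weight at least $(1+\eps)\sum_{v\in T}f(v)$.
\end{defn}

Applying the definition to the sets $\set{h>t}$ and integrating in $t$, we see that for every $h\colon V\to[0,\infty)$,
\begin{equation}\label{eq:dense}
  \sum_eg(e)\max(h(e^-),h(e^+))\geq(1+\eps)\sum_vf(v)h(v)\;.
\end{equation}

Suppose that a finite $\Gamma$-set maps equivariantly to $V$, and that a subset $S$ of it is minimal subject to spanning more than $(1+\eps)|S|$ edges. By minimality, every $T\subset S$ meets at least $(1+\eps)|T|$ of these edges. So counting the points of $S$ over each $v$, and the edges spanned by $S$ over each $e$, gives an $\eps$-dense weighting of $V$.

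\begin{defn}
  Fix $\kappa(\eps)>0$ with $200\kappa(\eps)^\eps\leq\frac12$. Let $V'$ be an $N$-lift of $V$.
  \begin{list}{$\circ$}{\leftmargin=6mm\itemsep=1mm}
  \item $V'$ is \emph{$\eps$-sparse} if every $S\subset V'$ with at most $\kappa(\eps)N$ points in each fiber spans at most $(1+\eps)|S|$ edges.
  \item $V'$ is \emph{$\eps$-spreading} if for every $\eps$-dense weighting $(f,g)$ of $V$ and every $h\colon V'\to\mathbb R$,
    \[
    \sum_dg(\bar d)\left(h(d^-)-h(d^+)\right)^2\geq\frac{\eps^2}{16}\sum_wf(\bar w)h_0(w)^2\;.
    \]
    Here $d$ and $w$ range over the edges and points of $V'$, and $h_0$ is obtained from $h$ by subtracting its mean on each fiber.
  \end{list}
\end{defn}

The first condition follows from a first moment calculation of a familiar type (compare \cite{al}). What matters for us is that $\kappa(\eps)$ does not depend on $V$.

\begin{lem}\label{lem:sparse}
  With high probability, a random lift of $V$ is $\eps$-sparse.
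\end{lem}

\begin{proof}
  A minimal counterexample $S$ gives a nonzero, integer-valued, $\eps$-dense weighting $(f,g)$ with $f\leq\kappa(\eps)N$. Fix $f$. Put $n=\sum_vf(v)$, and put $h(v)=\log(N/f(v))$ if $f(v)>0$ and $h(v)=0$ otherwise. There are at most $3^n\exp(\sum_vf(v)h(v))$ choices for $S$, and at most $\prod_e(f(e^-)+1)\leq4^n$ choices for $g$.

  Given $S$ and $g$, the probability that $S$ spans at least $g(e)$ edges over $e$ is at most $\binom{f(e^-)}{g(e)}(f(e^+)/N)^{g(e)}$. The same holds with the ends exchanged, so this probability is at most
  \[
  2^{f(e^-)+f(e^+)}\exp\left(-g(e)\max(h(e^-),h(e^+))\right)\;.
  \]
  By independence and \eqref{eq:dense}, the probability that this happens for all $e$ is at most $16^n\exp(-(1+\eps)\sum_vf(v)h(v))$. Since $3\cdot4\cdot16\leq200$, summing over $f$ bounds the probability of failure by
  \[
  \Big(1+\sum_{1\leq j\leq\kappa(\eps)N}\big(200(j/N)^\eps\big)^j\Big)^{|V|}-1\;.
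  \]
  The $j$th term of the sum is at most $2^{-j}$ and tends to $0$ as $N\to\infty$, so the bound tends to $0$.
\end{proof}

\begin{lem}\label{lem:spread}
  With high probability, a random lift of $V$ is $\eps$-spreading.
\end{lem}

\begin{proof}
  We first prove an inequality on the forest $\tilde V$.

  \begin{claim*}
    If $(f,g)$ is $\eps$-dense and $h\colon\tilde V\to\mathbb R$ has finite support, then
    \[
    \sum_dg(\bar d)(h(d^-)-h(d^+))^2\geq\frac{\eps^2}8I\;,\qquad\text{where } I=\sum_wf(\bar w)h(w)^2\;.
    \]
  \end{claim*}

  \begin{claimproof}
    Applying \eqref{eq:dense} to the fiber sums of $h^2$ gives
    \[
    \sum_dg(\bar d)\max(h(d^-)^2,h(d^+)^2)\geq(1+\eps)I\;.
    \]
    In a forest one can injectively assign to each edge one of its ends. Therefore the same sum with $\min$ in place of $\max$ is at most $I$, and so
    \[
    \sum_dg(\bar d)\left|h(d^-)^2-h(d^+)^2\right|\geq\eps I\;.
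    \]
    Since every point has degree $4$, we also have $\sum_dg(\bar d)(h(d^-)+h(d^+))^2\leq8I$. Now use the Cauchy--Schwarz inequality.
  \end{claimproof}

  To handle all weightings at once, consider tuples $c=(\xi_e,\zeta_e,\chi_v)$ of numbers in $[0,1]$, and the quadratic forms
  \[
  Q_c(u)=\sum_d\left(\xi_{\bar d}\,u(d^-)-\zeta_{\bar d}\,u(d^+)\right)^2+\sum_w\chi_{\bar w}\,u(w)^2
  \]
  on $\ell^2(V')$ and on $\ell^2(\tilde V)$. They are given by a pair of operators as in Theorem~\ref{thm:bc}, with $r=|V|$ and one permutation for each edge of $V$. These operators are Lipschitz functions of $c$, with a constant independent of $N$. Let $\mathcal K$ be the set of $c$ for which $Q_c(u)\geq(\eps^2/8)\|u\|^2$ on $\ell^2(\tilde V)$. Apply Theorem~\ref{thm:bc} to each point of a sufficiently fine finite net in $\mathcal K$. We find that with high probability,
  \begin{equation}\label{eq:Q}
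    Q_c(u)\geq(\eps^2/16)\|u\|^2
  \end{equation}
  for all $c\in\mathcal K$ and all $u\in\ell^2(V')$ with zero sum on each fiber.

  Given an $\eps$-dense weighting, let $\xi_e=\sqrt{g(e)/f(e^-)}$ and $\zeta_e=\sqrt{g(e)/f(e^+)}$, both read as $0$ if $g(e)=0$. Let $\chi$ be the indicator function of $\set{f=0}$. The claim, applied to $u/\sqrt f$ over $\set{f>0}$, shows that this tuple lies in $\mathcal K$. Then \eqref{eq:Q} with $u=\sqrt f\,h_0$ is the required inequality for $h_0$. Replacing $h_0$ by $h$ can only increase its left side, because $h_0(d^-)-h_0(d^+)$ sums to zero over the edges $d$ above any given edge of $V$.
\end{proof}

One more condition will give ergodicity, and will let us tell the actions apart.

\begin{lem}\label{lem:gap}
  Let $Z$ be another finite $\Gamma$-set. With high probability, a random lift $V'$ of $V$ satisfies $\langle\mathbf Ah,h\rangle\leq\frac72\|h\|^2$ for every function $h$ on $V'\times Z$ that sums to zero over each point of $V\times Z$.
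\end{lem}

\begin{proof}
  Apply Theorem~\ref{thm:bc} with $r=|V\times Z|$. The limiting operator is the adjacency operator of the $4$-regular forest $\tilde V\times Z$, whose norm is $2\sqrt3<\frac72$.
\end{proof}

We now construct finite $\Gamma$-sets $X_t$ for $t\in2^{<\omega}$, ordering the $t$ by length and then lexicographically. Let $X_\emptyset$ be a point. If $|t|=m+1$, let $X_t$ be an $N$-lift of $X_{t\rest m}$, with $N\geq2$, such that
\begin{itemize}
\item it is $\frac1k$-sparse and $\frac1k$-spreading for every $k\leq m+1$;
\item the conclusion of Lemma~\ref{lem:gap} holds for every previously constructed $Z=X_{t'}$.
\end{itemize}
These are finitely many conditions, each holding with high probability. For $\alpha\in2^\omega$, let $X^\alpha$ be the inverse limit of the $X_{\alpha\rest m}$, and let $\mu^\alpha$ be the limit of the uniform measures. This measure is invariant and nonatomic. Taking $Z=X_\emptyset$ at every level gives
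\begin{equation}\label{eq:gap}
  \langle\mathbf Ah,h\rangle\leq\tfrac72\|h\|^2\qquad\text{for all $h\in L^2(\mu^\alpha)$ of mean zero}\;,
\end{equation}
so $\mu^\alpha$ is ergodic.

When only one $\alpha$ is under discussion we write $X$, $\mu$, and $X_m$ for $X^\alpha$, $\mu^\alpha$, and $X_{\alpha\rest m}$. We identify subsets of $X_m$, and functions on $X_m$, with their pullbacks to $X$. Every clopen subset of $X$ arises in this way.

\begin{thm}\label{thm:lossless}
  For every $\eps>0$ there is $\delta(\eps)>0$ such that every clopen $S\subset X$ with $\mu(S)\leq\delta(\eps)$ satisfies $\ed(S)\leq(1+\eps)\mu(S)$.
\end{thm}

The idea is to follow the density of $S$ up the tower. If $S$ is dense, spreading prevents its density from becoming large through many small steps, by an argument in the spirit of Kakutani's theorem on product measures. So most points of $S$ see a large jump at some level. Adjacent points usually jump at the same level, and there sparseness applies.

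\begin{proof}
  We may assume that $1/\eps$ is an integer. Put
  \[
  \eta=\eps/20\;,\qquad m_0=1/\eta\;,\qquad C=128/\eps^2\;,\qquad J=4C/\eta\;,
  \]
  and let $K_j=\eta^{-2j}\max(4,1/\kappa(\eta))$ for $j\leq J$. Choose $\delta>0$ so that
  \begin{equation}\label{eq:delta}
    1/\delta>|X_{m_0}|\,\eta^{-1}\exp(4K_JC/\eta)\;.
  \end{equation}
  Suppose that $S\subset X_n$, with $n>m_0$, has $\mu(S)\leq\delta$ and $\ed(S)>(1+\eps)\mu(S)$. We may take $S$ to be a minimal such subset of $X_n$.

  Let $f=1_S/\mu(S)$, let $\nu=f\mu$, and let $g(x,s)=f(x)1_S(sx)$ for $s=a,b$. Write $\EE_m$ for conditional expectation onto $X_m$ with respect to $\mu$, and put $f_m=\EE_mf$ and $g_m(\cdot,s)=\EE_mg(\cdot,s)$. By minimality, $(f_m,g_m)$ is an $\eps$-dense weighting of $X_m$ for $m\leq n$. Let $r_m=f_{m+1}/f_m$, read as $1$ where $f_m=0$, so that $\EE_mr_m=1$. Finally let
  \[
  \Delta_m=\EE_m(\sqrt{r_m}-1)^2=2-2\EE_m\sqrt{r_m}\;.
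  \]
  Below, sums and products over $m$ run over $m_0\leq m<n$, and $s$ runs over $\set{a,b}$.

  \begin{claim*}
    $\sum_m\int\Delta_m\,d\nu\leq C$.
  \end{claim*}

  \begin{claimproof}
    The numbers $W_m=\sum_s\int\sqrt{f_m(x)f_m(sx)}\,d\mu(x)$ lie in $[0,2]$. Since $\EE_mr_m=1$,
    \[
    W_m-W_{m+1}=\frac12\sum_s\int\sqrt{f_m(x)f_m(sx)}\left(\sqrt{r_m(x)}-\sqrt{r_m(sx)}\right)^2d\mu(x)\;.
    \]
    We have $\sqrt{f_m(x)f_m(sx)}\geq g_m(x,s)$, and the variance of $\sqrt{r_m}$ on a fiber is $1-(\EE_m\sqrt{r_m})^2\geq\Delta_m/2$. As $X_{m+1}$ is an $\eps$-spreading lift of $X_m$, it follows that
    \[
    W_m-W_{m+1}\geq\frac{\eps^2}{64}\int f_m\Delta_m\,d\mu=\frac{\eps^2}{64}\int\Delta_m\,d\nu\;.
    \]
    Now sum over $m$.
  \end{claimproof}

  For $r\geq4$ we have $r\leq4(\sqrt r-1)^2$. Hence
  \[
  \sum_m\nu\set{r_m\geq4}=\sum_m\int_{\set{r_m\geq4}}f_mr_m\,d\mu\leq4C\;.
  \]
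  The $J$ intervals $(K_j,K_{j+1}]$ are disjoint, so we can choose $K=K_j$ with $j<J$ such that the set
  \[
  Y_1=\set{x:K<r_m(x)\leq\eta^{-2}K\text{ for some }m\in[m_0,n)}
  \]
  has $\nu(Y_1)\leq\eta$. Let $\tau(x)$ be the least $m\in[m_0,n)$ with $r_m(x)>K$, and let $Y_2$ be the set of $x$ for which there is no such $m$.

  \begin{claim*}
    $\nu(Y_2)\leq2\eta$.
  \end{claim*}

  \begin{claimproof}
    For all $r\geq0$,
    \[
    r\min(r,K)\leq2r-1+4K(\sqrt r-1)^2\;.
    \]
    For $r\leq K$ this follows from $(\sqrt r+1)^2\leq4K$, and for $r>K$ from $r\leq4(\sqrt r-1)^2$. So the conditional expectation of $\min(r_m,K)$ onto $X_m$ with respect to $\nu$, namely $\EE_m(r_m\min(r_m,K))$, is at most $1+4K\Delta_m$. Consequently
    \[
    M=\prod_m\min(r_m,K)\exp(-4K\Delta_m)
    \]
    satisfies $\int M\,d\nu\leq1$. By Markov's inequality, outside a set of $\nu$-measure at most $2\eta$ we have both $M\leq1/\eta$ and $\sum_m\Delta_m\leq C/\eta$. At a point of $S\cap Y_2$ where both hold, we would have
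    \[
    1/\mu(S)=f_{m_0}\prod_mr_m\leq|X_{m_0}|\,\eta^{-1}\exp(4KC/\eta)\;,
    \]
    contrary to \eqref{eq:delta}.
  \end{claimproof}

  Give a set $D$ of edges the weight $\sum_s\int1_D(x,s)g(x,s)\,d\mu(x)$. The total weight is $\ed(S)/\mu(S)>1+\eps$. We bound it by dividing the edges spanned by $S$ into three groups.

  First, the edges with an end in $Y_1\cup Y_2$ have weight at most $4\nu(Y_1\cup Y_2)\leq12\eta$.

  Second, call $(x,s)$ \emph{unbalanced} if for some $m\leq n$, one of $f_m(x)$ and $f_m(sx)$ is less than $\eta$ times the other. Fix $s$, and let $D_m$ be the set of $x$ for which $m$ is least with $f_m(sx)<\eta f_m(x)$. Since $D_m$ is a subset of $X_m$,
  \[
  \int_{D_m}g(x,s)\,d\mu=\int_{D_m}g_m(x,s)\,d\mu\leq\int_{D_m}f_m(sx)\,d\mu\leq\eta\,\nu(D_m)\;.
  \]
  The sets $D_m$ are disjoint, and the case with the ends exchanged is symmetric. So the unbalanced edges have weight at most $4\eta$.

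  Third, let $(x,s)$ be any other edge spanned by $S$. Then $r_m(x)/r_m(sx)\in[\eta^2,\eta^{-2}]$ for all $m$. Neither end is in $Y_1$, so $r_m(x)>K$ if and only if $r_m(sx)>K$, for $m\in[m_0,n)$. Neither end is in $Y_2$, so both lie in the same set $T_m=\set{\tau=m}$. Now $T_m$ is a subset of $X_{m+1}$ on which $r_m>K$, so it occupies at most a fraction $1/K\leq\kappa(\eta)$ of each fiber. By $\eta$-sparseness, the edges spanned by $T_m$ have weight at most
  \begin{align*}
    \sum_s\int_{T_m\cap s^{-1}T_m}\min(f_{m+1}(x),f_{m+1}(sx))\,d\mu
    &=\int_0^\infty\ed\left(T_m\cap\set{f_{m+1}>t}\right)dt\\
    &\leq(1+\eta)\,\nu(T_m)\;.
  \end{align*}
  Thus the third group has weight at most $1+\eta$.

  Altogether $1+\eps<1+17\eta$, a contradiction.
\end{proof}

\section{Null sets are hyperfinite}

In this section we deduce Theorem~\ref{thm:main}(i) from Theorem~\ref{thm:lossless}. We begin by discarding the points with nontrivial stabilizer.

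\begin{lem}
  The invariant Borel set $Y\subset X$ on which $\Gamma$ acts freely is conull.
\end{lem}

\begin{proof}
  No finite $T\subset X$ spans more than $|T|$ edges. Otherwise its image in $X_n$, for large $n$, would violate Theorem~\ref{thm:lossless} with $\eps<1/|T|$. Hence every orbit is infinite and contains at most one cycle. Each orbit outside $Y$ contains exactly one, and taking the least point of that cycle in a Borel linear order gives a Borel transversal for $X\smallsetminus Y$. A Borel transversal of infinite orbits is null for any invariant probability measure, and so is its saturation.
\end{proof}

Let $E$ be the orbit equivalence relation on $Y$. We write $E^\alpha$ and $Y^\alpha$ when the branch matters. Our aim is to orient the edges of a null set so that each point has out-degree barely more than $1$, in the following sense.

\begin{defn}
  A \emph{fractional orientation} of a subset $C$ of a $\Gamma$-set assigns a number $p(x,s)\in[0,1]$ to each $x\in C$ and $s\in\Sigma$ with $sx\in C$, in such a way that $p(x,s)+p(sx,s^{-1})=1$. Its \emph{out-degree} at $x$ is $\out(x)=\sum_sp(x,s)$.
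\end{defn}

For clopen sets, this is the fractional form of a classical theorem of Hakimi \cite{hakimi}.

\begin{lem}\label{lem:hakimi}
  Every clopen $C\subset X$ with $\mu(C)\leq\delta(\eps)$ has a Borel fractional orientation with all out-degrees at most $1+\eps$.
\end{lem}

\begin{proof}
  View $C$ as a subset of some $X_n$, and choose a fractional orientation there that minimizes $\sum_x\out(x)^2$. If $p(x,s)>0$, then $\out(sx)\geq\out(x)$, since otherwise we could improve the sum by decreasing $p(x,s)$ slightly. So $T=\set{x:\out(x)>1+\eps}$ spans exactly $\sum_{x\in T}\out(x)$ edges. By Theorem~\ref{thm:lossless}, $T$ is empty. Now pull the orientation back to $X$.
\end{proof}

A null set is covered by an increasing union of small clopen sets, but the orientations given by Lemma~\ref{lem:hakimi} need not converge along this union. We will glue them together instead, which is possible when the sets are convex.

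\begin{defn}
  A subset $C$ of a $\Gamma$-set is \emph{$L$-convex} if it contains every reduced path of length at most $L$ whose two endpoints lie in $C$. The \emph{$L$-hull} of a set is the intersection of its $L$-convex supersets.
\end{defn}

\begin{lem}\label{lem:hull}
  If $S\subset X$ is clopen and $(5L+2)\mu(S)\leq\delta(\frac1{4L})$, then the $L$-hull of $S$ is clopen and has measure at most $(4L+2)\mu(S)$.
\end{lem}

\begin{proof}
  Suppose that $\emptyset\neq S\subset X_n$, and define sets $S=S_0\subset S_1\subset\cdots$ in $X_n$ as follows. If $S_i$ is not $L$-convex, there is a reduced path of length between $2$ and $L$ with its endpoints in $S_i$ and all other points outside $S_i$. Add these points to form $S_{i+1}$. The process ends with an $L$-convex set, whose preimage in $X$ is also $L$-convex. Each point of $X$ above an added point lies on a lift of the chosen path, so this preimage is the $L$-hull of $S$.

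  Suppose that $k$ points are added at step $i$, so that $1\leq k<L$. Count the pairs $(x,s)\in S_i\times\Sigma$ with $sx\in S_i$; there are $2|X_n|\ed(S_i)$ of them. Each new point contributes at least two new pairs, because the path is reduced, and the initial point of the path contributes another. So the count increases by at least $2k+1\geq2k(1+\frac1{2L})$. It follows that for all $i$,
  \[
  \ed(S_i)\geq\left(1+\tfrac1{2L}\right)(\mu(S_i)-\mu(S))\;.
  \]
  If $\mu(S_i)\leq\delta(\frac1{4L})$, then also $\ed(S_i)\leq(1+\frac1{4L})\mu(S_i)$, and these inequalities give $\mu(S_i)\leq(4L+2)\mu(S)$. In that case
  \[
  \mu(S_{i+1})\leq\mu(S_i)+L\mu(S)\leq\delta(\tfrac1{4L})\;.
  \]
  The bound therefore holds for all $i$ by induction.
\end{proof}

\begin{prop}\label{prop:orient}
  Let $B\subset X$ be a null Borel set. For every integer $R\geq1$, $B$ has a Borel fractional orientation with all out-degrees at most $1+2/R$.
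\end{prop}

\begin{proof}
  Let $L=2R+1$. Cover $B$ by an open set of very small measure, write this set as an increasing union of clopen sets, and take their $L$-hulls. By Lemma~\ref{lem:hull}, we obtain $L$-convex clopen sets
  \[
  \emptyset=C_0\subset C_1\subset C_2\subset\cdots\;,
  \]
  each of measure at most $\delta(1/R)$, whose union $C$ contains $B$. It suffices to orient $C$. Let $q_j$ be a Borel fractional orientation of $C_j$ with out-degrees at most $1+1/R$. For $j\geq1$, let $d_j(x)\leq\infty$ be the graph distance from $x$ to $C_{j-1}$.

  \begin{claim*}
    If $1\leq d_j(x)\leq R$, then one letter $s\in\Sigma$ has $d_j(sx)=d_j(x)-1$, and the other three have $d_j(sx)=d_j(x)+1$.
  \end{claim*}

  \begin{claimproof}
    Let $s_0$ be the first letter of a shortest path from $x$ to $C_{j-1}$. Suppose that $s\neq s_0$ and $d_j(sx)\leq d_j(x)$. Then a shortest path from $sx$ to $C_{j-1}$ does not begin with $s^{-1}$. Traverse the first path backward, apply $s$, and follow the second path. The result is a reduced path of length at most $2R+1$, with endpoints in $C_{j-1}$, which passes through $x$. This contradicts convexity.
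  \end{claimproof}

  We will direct edges toward $C_{j-1}$ when they are close to it, and interpolate to $q_j$ farther away. Put $t(k)=\max(0,1-(k-1)/R)$, so that $t(1)=1$ and $t(k)=0$ for $k>R$, including $k=\infty$. Given $x,sx\in C$, let $j$ be least such that both lie in $C_j$, and let $k=\max(d_j(x),d_j(sx))\geq1$. Let $o(x,s)$ be $1$ if $d_j(sx)<d_j(x)$ and $0$ otherwise, and define
  \[
  p(x,s)=t(k)\,o(x,s)+(1-t(k))\,q_j(x,s)\;.
  \]
  If $t(k)>0$, then $d_j(x)\neq d_j(sx)$ by the claim. Hence $p$ is a fractional orientation, and it is clearly Borel.

  Let $x\in C_j\smallsetminus C_{j-1}$. If $sx\in C\smallsetminus C_j$, then this edge is treated at a later stage with $k=1$ and $o(x,s)=0$, so $p(x,s)=0$. The other edges at $x$ are treated at stage $j$. Put $k=d_j(x)$. If $k>R$, then $p$ agrees with $q_j$ on these edges. If $k\leq R$, then the claim gives
  \[
  \out(x)\leq t(k)+(1-t(k+1))\sum_sq_j(x,s)\leq t(k)-t(k+1)+1+\frac1R=1+\frac2R\;.\qedhere
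  \]
\end{proof}

On a tree, a fractional orientation with all out-degrees equal to $1$ amounts to a probability measure on the ends. Averaging along the rays to these ends produces almost invariant vectors, and the next proof is an approximate version of this.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
  If $\mu(B)>0$, then $\Gamma$ acts freely on the saturation of $B$ and preserves a probability measure there, so $E\rest B$ is not hyperfinite.

  Suppose that $\mu(B)=0$. We may assume that $B\subset Y$ is invariant, so that its graph is a $4$-regular forest, with graph metric $d$. Let $b_k$ be the size of a ball of radius $k$. Fix $n\geq1$ and $\eps=1/b_n$. By Proposition~\ref{prop:orient}, $B$ has a Borel fractional orientation with out-degrees at most $1+\eps$. Write $p(x,sx)$ for $p(x,s)$, and put $D(z)=1+\eps-\out(z)\geq0$.

  For $z\neq x$ in the orbit of $x$, let $q_x(z)=p(z',z)$, where $z'$ precedes $z$ on the geodesic from $x$. Let $q_x(x)=1$. For every $z$, the sum of $q_x$ over the neighbors of $z$ that are farther from $x$ equals $q_x(z)+\eps-D(z)$. By induction, for $1\leq k\leq n+1$,
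  \begin{equation}\label{eq:flow}
    \sum_{d(x,z)=k}q_x(z)+\sum_{d(x,z)<k}D(z)=1+\eps b_{k-1}\in[1,2]\;.
  \end{equation}
  Define
  \[
  \Lambda_x(z)=q_x(z)\,1_{\set{1\leq d(x,z)\leq n}}+\max(n-d(x,z),0)\,D(z)\;.
  \]
  Summing \eqref{eq:flow} over $1\leq k\leq n$ shows that $\|\Lambda_x\|_1$ is independent of $x$ and is at least $n$.

  Let $x,y$ be adjacent. Then $q_x(z)=q_y(z)$ for $z\neq x,y$. So the first terms of $\Lambda_x(z)$ and $\Lambda_y(z)$ can differ only when $z\in\set{x,y}$, or when one of $d(x,z),d(y,z)$ is $n$ and the other is $n+1$. By \eqref{eq:flow}, these differences total at most $1+2+2$. The second terms differ by at most $D(z)$, and only when $d(x,z)\leq n$, so their differences total at most $2$. The vectors $\lambda_x=\Lambda_x/\|\Lambda_x\|_1$ therefore satisfy $\|\lambda_x-\lambda_y\|_1\leq7/n$. By Theorem~\ref{thm:nv}, $E\rest B$ is hyperfinite.
\end{proof}

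\section{Borel boundedness and Borel reducibility}

The next two parts of Theorem~\ref{thm:main} use only ergodicity and part (i).

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
  By (i), $E$ is not hyperfinite. Given a Borel $\phi\colon Y\to\omega^\omega$, choose $h\in\omega^\omega$ with $\mu\set{x:\phi(x)(n)>h(n)}<2^{-n}$ for all $n$. By the Borel--Cantelli lemma, the invariant Borel set
  \[
  B=\set{x\in Y:\phi(\gamma x)\not\leq^*h\text{ for some }\gamma\in\Gamma}
  \]
  is null. So $E\rest B$ is an increasing union of finite Borel equivalence relations $F_n$. Let $\psi(x)=h$ for $x\notin B$, and let $\psi(x)(n)=\max\set{\phi(y)(n):y\mathrel{F_n}x}$ for $x\in B$. Then $\psi$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
  Since $E$ is not hyperfinite, $E_0<_BE$. Let $f$ be a Borel reduction of $F$ to $E$. Its image is analytic, hence measurable. If the image is null, it lies in a null Borel set, and (i) gives $F\leq_BE_0$. Otherwise, by the Jankov--von Neumann uniformization theorem, $f$ has a Borel right inverse on a Borel set of positive measure. The saturation $B$ of this set is conull, and $E\rest B\leq_BF$. It remains to show that $E\leq_BE\rest B$.

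  As $E\rest B$ is nonsmooth, the disjoint union of continuum many copies of $E_0$, which is hyperfinite, is Borel reducible to it. The saturations of the images of these copies are disjoint Borel sets, so one of them, say $N$, is null. The restriction of $E$ to $N\cup(Y\smallsetminus B)$ is hyperfinite by (i), so it is Borel reducible to the nonsmooth relation $E\rest N$. Extend such a reduction by the identity on $B\smallsetminus N$.
\end{proof}

To obtain many incomparable examples we use a separability argument, of the kind used for treeable relations in \cite{hjorth,ioana,cm}.

\begin{prop}\label{prop:countable}
  For each $\alpha\in2^\omega$, there are only countably many $\beta$ with $E^\beta\leq_BE^\alpha$.
\end{prop}

\begin{proof}
  Suppose that uncountably many $\beta$ admit a reduction $f_\beta$. By the Lusin--Novikov theorem, there are Borel injections $\theta_\beta\colon Y^\beta\to Y^\alpha\times\omega$ with first coordinate $f_\beta$. Consider the set of pairs $((y,i),(y',i'))$ with $y\mathrel{E^\alpha}y'$. It carries the $\sigma$-finite measure $M$ given by $\mu^\alpha$ in the coordinate $y$ and counting measure in the others. For $s=a,b$, let $\pi_{\beta,s}$ be the image of $\mu^\beta$ under $x\mapsto(\theta_\beta(x),\theta_\beta(sx))$.

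  By Theorem~\ref{thm:main}(i), the preimage under $f_\beta$ of a null Borel set is null, so $\pi_{\beta,s}\ll M$. Since $L^1(M)$ is separable, there are $\beta\neq\beta'$ such that the minimum $\pi_s=\pi_{\beta,s}\wedge\pi_{\beta',s}$ has mass greater than $0.9$ for both $s$. Both marginals of $\pi_s$ are bounded by
  \[
  \nu=(\theta_\beta)_*\mu^\beta\wedge(\theta_{\beta'})_*\mu^{\beta'}\;.
  \]
  Let $\Theta(z)=(\theta_\beta^{-1}(z),\theta_{\beta'}^{-1}(z))$, which is defined $\nu$-almost everywhere, and let $\lambda=\Theta_*\nu$. This is a measure on $X^\beta\times X^{\beta'}$ of mass at most $1$. It concentrates on the graph of a partial Borel function, so it is singular to $\mu^\beta\times\mu^{\beta'}$. Moreover, $\Theta(z')=s\Theta(z)$ for $\pi_s$-almost every $(z,z')$. So the image $\lambda_s$ under $\Theta$ of the first marginal of $\pi_s$ has mass greater than $0.9$, and satisfies $\lambda_s\leq\lambda$ and $s_*\lambda_s\leq\lambda$.

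  Let $u_n$ be the square root of the density of the projection of $\lambda$ to $X_{\beta\rest n}\times X_{\beta'\rest n}$. In $L^2(\mu^\beta\times\mu^{\beta'})$ we have $\|u_n\|\leq1$. The corresponding density for $\lambda_s$ is at most $u_n(x)u_n(sx)$, so
  \[
  \langle\mathbf Au_n,u_n\rangle=2\sum_{s=a,b}\int u_n(x)u_n(sx)\geq3.6\;.
  \]
  By singularity and martingale convergence, $u_n\to0$ almost everywhere, and hence weakly.

  Say that $\beta$ precedes $\beta'$ lexicographically, and fix $k$ with $\beta\rest k\neq\beta'\rest k$. Starting from $X_{\beta\rest k}\times X_{\beta'\rest k}$, lift the first and second factors alternately. At each step, the new factor was constructed later than the other one, so the conclusion of Lemma~\ref{lem:gap} applies. Thus $\langle\mathbf Ah,h\rangle\leq3.5\|h\|^2$ on the orthogonal complement of the finite-dimensional invariant space $L^2(X_{\beta\rest k}\times X_{\beta'\rest k})$. The projection of $u_n$ onto that space tends to $0$, so $\limsup_n\langle\mathbf Au_n,u_n\rangle\leq3.5$, a contradiction.
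\end{proof}

By Theorem~\ref{thm:main}(iii), any two comparable $E^\alpha$ are bireducible. By Proposition~\ref{prop:countable}, each bireducibility class contains $E^\alpha$ for only countably many $\alpha$. Choosing one $\alpha$ from each class completes the proof of Theorem~\ref{thm:main}.

\section{The pseudo-intersecting property}

A fixed function can bound $\phi(x)$ for almost every $x$, and this is what made Theorem~\ref{thm:main}(ii) possible. Pseudo-intersections are more demanding. Through the usual coding of partial slaloms, they confine a sequence of colors to small finite sets, and this forces finite components.

\begin{proof}[Proof of Theorem~\ref{thm:diagram}(i)]
  One direction is contained in Theorem~\ref{thm:cs}. Conversely, let $E$ be a countable Borel equivalence relation on $X$ with property $\sfp$. By the Feldman--Moore theorem, $E$ is induced by a Borel action of a countable group $\set{\gamma_i:i\in\omega}$. Let $G_n$ be the graph joining $x$ to $\gamma_i^{\pm1}x$ for $i\leq n$. It has bounded degree, so by \cite[Proposition~4.6]{kst} there are $k_n\in\omega$ and a Borel map $c_n\colon X\to k_n$ that is injective on each set of $G_n$-diameter at most $n$.

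  We replace $\omega$ by the countably infinite set
  \[
  I=\set{(n,F):n\geq1,\ F\subset k_n,\ |F|\leq n}\;,
  \]
  and call $n$ the \emph{level} of $(n,F)$. Each level is finite. Put
  \[
  A(x)=\set{(n,F)\in I:c_n(x)\in F}\;.
  \]
  Any $j$ of these sets have a common element at every level $n\geq j$. So property $\sfp$ applies to $\phi(x)(i)=A(\gamma_ix)$. It yields a Borel homomorphism $\psi$ from $E$ to $=^*$ such that $\psi(x)$ is infinite and $\psi(x)\subset^*A(x)$.

  Let $\psi_m(x)$ be the part of $\psi(x)$ at levels $m$ and above. Let $H_m$ consist of the edges $\set{x,y}$ of $G_m$ such that
  \[
  \psi_m(x)=\psi_m(y)\subset A(x)\cap A(y)\;.
  \]
  The Borel graphs $H_m$ increase, and any two distinct $E$-equivalent points are adjacent in one of them. It suffices to show that each $H_m$ has finite components.

  Let $C$ be a component with more than one point. Then $\psi_m$ is constant on $C$, and we may choose $(n,F)$ in its value. We have $n\geq m$, and $c_n(x)\in F$ for all $x\in C$. If $|C|>n$, then $C$ has a connected subset of size $n+1$. This subset has $G_n$-diameter at most $n$, so it receives $n+1$ different colors, all in $F$. This contradicts $|F|\leq n$.
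\end{proof}

\section{The new diagram}

We now prove the rest of Theorem~\ref{thm:diagram}. The resulting picture is shown in Figure~\ref{fig:diagram}.

\begin{figure}[ht]
  \begin{tikzpicture}[xscale=1.4,yscale=1.05]
    \node (s) at (0,0) {$\sfs$ = smooth};
    \node (p) at (0,1) {$\sfp$ = hyperfinite};
    \node (b) at (0,2) {$\sfb$};
    \node (a) at (1.5,2) {$\sfa$};
    \node (t) at (-1,3) {$\sft$};
    \node (d) at (0,3) {$\sfd$};
    \node (r) at (1,3) {$\sfr$};
    \node (i) at (0.5,4) {$\sfi$};
    \node (u) at (1.5,4) {$\sfu$};
    \foreach \x/\y in {s/p,p/b,p/a,b/t,b/d,b/r,r/i,r/u}
      \draw[->] (\x) -- (\y);
    \draw[dashed] (-2,1.5) -- (2.4,1.5);
  \end{tikzpicture}
  \caption{No property above the dashed line implies hyperfiniteness\label{fig:diagram}}
\end{figure}

\begin{lem}
  $\sfb\rightarrow\sft$.
\end{lem}

\begin{proof}
  Let $E$ be Borel bounded and induced by the countable group $\set{\gamma_i:i\in\omega}$, and let $\phi$ be as in property $\sft$. By the boundedness theorem for analytic sets of well-orders, the order types of the families $\mathcal A(x)$ modulo finite sets are bounded by a countable ordinal. For each $\rho$ below this bound, send $x$ to the first set $\phi(x)(n)$ of rank $\rho$, or to $\omega$ if there is none. This map is a Borel homomorphism from $E$ to $=^*$. List these homomorphisms as $A_0,A_1,\ldots$, with repetitions if necessary. For each $x$ the sets $A_j(x)$ form a centered family, which includes every member of $\mathcal A(x)$ up to a finite difference.

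  Let $h(x)(k)$ be the least $m$ such that $A_j(x)\smallsetminus m=A_j(\gamma_ix)\smallsetminus m$ for all $i,j\leq k$. Choose a Borel homomorphism $h'$ from $E$ to $=^*$ with $h(x)\leq^*h'(x)$ for all $x$. Let $z_k(x)$ be the least element of $A_0(x)\cap\cdots\cap A_k(x)$ that is at least $\max(k,h'(x)(k))$. If $y=\gamma_ix$, then for large $k$ we have $h'(y)(k)=h'(x)(k)\geq h(x)(k)$, and so $z_k(y)=z_k(x)$. Hence $\psi(x)=\set{z_k(x):k\in\omega}$ defines a homomorphism to $=^*$. Each $\psi(x)$ is infinite and almost contained in every $A_j(x)$.
\end{proof}

Together with Theorems~\ref{thm:main} and~\ref{thm:cs}, this shows that our examples have properties $\sfb$, $\sfd$, $\sfr$, $\sfu$, $\sfi$, and $\sft$. The last property needs a separate argument.

\begin{lem}
  Each relation $E=E^\alpha$ has property $\sfa$.
\end{lem}

\begin{proof}
  Let $\phi$ be as in property $\sfa$. Let $\mathcal C$ be the countable collection of sets that are atoms of the distribution of $\phi(x)(n)$ for some $n$. By ergodicity, $\mathcal C\subset\mathcal A(x)$ for almost every $x$. Since $\mathcal A(x)$ is an infinite almost disjoint family, no finite union of members of $\mathcal C$ is cofinite. So some infinite $W\subset\omega$ is almost disjoint from every member of $\mathcal C$.

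  \begin{claim*}
    For each $n$, the measure of $B_z=\set{x:z\in\phi(x)(n)}$ tends to $0$ as $z\to\infty$ in $W$.
  \end{claim*}

  \begin{claimproof}
    Write $A(x)=\phi(x)(n)$, and fix $\eps>0$. The distribution of $A(x)$ has no atoms outside $\mathcal C$. So we can partition $\set{x:A(x)\notin\mathcal C}$ into finitely many Borel sets $P_i$ with $\sum_i\mu(P_i)^2<\eps$, in such a way that $A$ takes different values on different pieces.

    By \eqref{eq:gap}, the powers of $(4+\mathbf A)/8$ converge on $L^2(\mu)$ to the projection onto the constants. Hence there is an averaging operator $Th(x)=\sum_\gamma w(\gamma)h(\gamma x)$, where $w$ is a finitely supported probability vector on $\Gamma$, such that $\sum_i\|T1_{P_i}\|^2<\eps$. For $\gamma,\gamma'\in\Gamma$, the set $A(\gamma x)\cap A(\gamma'x)\cap W$ is finite unless $\gamma x$ and $\gamma'x$ lie in the same $P_i$. Expanding the squares and using Fatou's lemma, we obtain
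    \[
    \limsup_{z\in W}\mu(B_z)^2\leq\limsup_{z\in W}\|T1_{B_z}\|^2\leq\sum_i\|T1_{P_i}\|^2<\eps\;.\qedhere
    \]
  \end{claimproof}

  Choose $z_0<z_1<\cdots$ in $W$ such that the set of $x$ with $z_j\in\bigcup_{n\leq j}\phi(x)(n)$ has measure less than $2^{-j}$. By the Borel--Cantelli lemma, $\set{z_j:j\in\omega}$ is almost disjoint from every member of $\mathcal A(x)$, for all $x$ in an invariant conull Borel set. Let this be the value of $\psi$ there. On the complement $E$ is hyperfinite, so Theorem~\ref{thm:cs} supplies the rest of $\psi$.
\end{proof}

Theorem~\ref{thm:diagram} is now proved. In particular, Borel boundedness is a sufficient condition for an increasing union of hyperfinite relations to be hyperfinite, while being strictly weaker than hyperfiniteness. Whether any of the properties lies in this position was left open in \cite[Section~4]{cs}.

The union problem itself is not settled by our results. Nor have we determined the remaining implications above the dashed line in Figure~\ref{fig:diagram}.

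\begin{question}
  Does $\sfb$ imply $\sfa$? Does any of $\sfd$, $\sfr$, $\sfu$, $\sfi$, $\sft$, $\sfa$ imply $\sfb$?
\end{question}

\end{document}
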